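# Sharp estimates up to the boundary for solutions of Abreu's equation

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

This paper concerns convex solutions of Abreu's equation

$$S(u):=-\sum_{i,j}\frac{\partial^2u^{ij}}{\partial x^i\partial x^j}=A \tag{1}$$

on a bounded convex domain $\Omega\subset\mathbf R^n$, $n\ge2$. Here $(u^{ij})$ is the inverse of the Hessian $D^2u$, and $A$ is bounded and smooth in $\Omega$. Donaldson [D2] attached boundary conditions to (1) in two settings: polytopes (his Case 1) and smooth strictly convex domains (his Case 2). We work in Case 2. So $\partial\Omega$ is smooth with positive definite second fundamental form $\mathrm{II}$, and carries a measure $d\sigma=\sigma\,dS$ with $\sigma$ smooth and positive. His class $\mathcal S_{\Omega,\sigma}$, recalled in (2.3), consists of functions behaving like $\sigma^{-1}d\log d$, where $d$ is the distance to $\partial\Omega$.

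The problem is associated with the functionals

$$\mathcal L(f)=\int_{\partial\Omega}f\,d\sigma-\int_\Omega Af,\qquad \mathcal F(f)=-\int_\Omega\log\det D^2f+\mathcal L(f). \tag{2}$$

We consider $\mathcal F$ on the set $\mathcal C$ of smooth functions on $\Omega$ with positive definite Hessian and integrable radial boundary values. Take $0\in\Omega$ as base point, and call $f$ *normalised* if $f\ge f(0)=0$. The stability hypothesis of [D2] is the following.

**Condition 1.** *$\mathcal L$ vanishes on affine functions, and for some $\lambda>0$ we have $\int_{\partial\Omega}f\,d\sigma\le\lambda\mathcal L(f)$ for all normalised continuous convex $f$ on $\overline\Omega$.*

For example, it holds on any such $\Omega$ with barycentre $0$ if $A=n$ and $\sigma=x\cdot\nu$, where $\nu$ is the outward normal.

Theorem 1 of [D2] says that when $n=2$, Condition 1 gives interior bounds $K^{-1}\le D^2u\le K$ and $|\nabla^ku|\le C_k$ for normalised solutions in $\mathcal S_{\Omega,\sigma}$. The dependence of the bounds on $d$ is not determined there. Donaldson also suggests that extrema of $\mathcal F$ should lie in $\mathcal S_{\Omega,\sigma}$.

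For polytopes, the interior estimates were extended to all dimensions by Chen, Han, Li and Sheng [CHLS]. For Delzant polytopes, existence and boundary regularity come from [D3] and from the work of Chen and Cheng [CC]. On smooth domains, Chen, Li and Sheng [CLS1] solved a different problem, in which the boundary values of $u$ are prescribed, and Le [L] proved $\det D^2u\ge c/(d|\log d|)$ for solutions whose determinant tends to infinity at the boundary.

We settle Case 2 in every dimension, with the optimal dependence on $d$. Unless stated otherwise, constants depend only on $n$, on upper bounds for $\lambda$, $\sup|A|$, the diameter and finitely many derivatives of $\partial\Omega$ and $\sigma$, and on lower bounds for $\mathrm{II}$, $\sigma$ and $d(0)$. The symbol $\simeq$ means that each side is bounded by such a constant times the other.

**Theorem 1.** *Let $n\geq2$ and assume Condition 1. Then $\mathcal F$ has a unique normalised minimiser $u\in\mathcal C$. It solves (1), and any normalised solution in $\mathcal S_{\Omega,\sigma}$ is equal to it.*

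*(a) There is a constant $d_0>0$ such that $D^2u\simeq I$ where $d\ge d_0$, and*

$$D^2u\simeq\frac{\nabla d\otimes\nabla d}{d}+|\log d|\,I\qquad\text{where } d\le d_0. \tag{3}$$

*On compact subsets of $\Omega$ all derivatives of $u$ are bounded, with constants depending also on the subset and on local bounds for derivatives of $A$.*

*(b) Suppose $A\in C^\infty(\overline\Omega)$, and let constants depend on its derivatives. Write $y$ for the nearest boundary point. There are $u_0,u_1\in C^\infty(\partial\Omega)$ such that, for $d\le d_0$,*

$$u=u_0(y)+\frac d{\sigma(y)}\Big(\log d-(n-1)\log|\log d|+u_1(y)+R\Big), \tag{4}$$

*where $|(d\,\partial_d)^j\nabla_y^kR|\le C_{jk}\log|\log d|/|\log d|$ for all $j,k\ge0$. In particular $u\in\mathcal S_{\Omega,\sigma}$, and $|\nabla^ku|\simeq d^{1-k}$ near the boundary for each $k\ge2$.*

**Corollary 1.** *For $A\in C^\infty(\overline\Omega)$ the following are equivalent: Condition 1 holds; $\mathcal F$ has a minimiser in $\mathcal C$; equation (1) has a solution in $\mathcal S_{\Omega,\sigma}$. Every minimiser lies in $\mathcal S_{\Omega,\sigma}$.*

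The bound (3) involves no derivatives of $A$, and it gives $\det D^2u\simeq d^{-1}|\log d|^{n-1}$. The double logarithm in (4) shows that $u-\sigma^{-1}d\log d$ is never Lipschitz, in contrast with the polytope case. Positivity of $\mathrm{II}$ is used throughout, and we claim nothing for polytopes or for boundaries whose curvature vanishes somewhere.

Section 2 collects elementary facts. Section 3 proves a Hölder estimate on sections where the Monge–Ampère density is comparable to an exponential. Section 4 constructs the solution and bounds its determinant, following the strategy of Chen and Cheng. Section 5 shows that all rescaled limits at the boundary are flat. Section 6 estimates tangential derivatives and completes the proof.

## 2. Preliminaries

### 2.1 Basic formulae

Suppose $\xi=\nabla u$ maps $\Omega$ diffeomorphically onto $\mathbf R^n$, and let $\phi(\xi)$ be the Legendre transform, so $D^2\phi=(u^{ij})$. We regard functions of $x$ also as functions of $\xi$. Put $L=\log\det D^2u$ and $v^j=u^{ij}L_i=\partial L/\partial\xi_j$. Norms in the metric $g=u_{ij}dx^idx^j$ are written $|\cdot|_g$; unmarked norms are Euclidean. The operator

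$$\Delta f=(u^{ij}f_i)_j=u^{ij}f_{ij}-v\cdot\nabla f=\operatorname{tr}\big((D^2\phi)^{-1}D^2_\xi f\big) \tag{5}$$

is symmetric for the measure $dx=e^{-L}d\xi$. We have $S(u)=\Delta L$, $\Delta\xi_k=0$ and $\Delta\phi=n$. For a convex function $f$ of $\xi$, the arithmetic–geometric mean inequality gives

$$\Delta f\ge n\,(e^L\det D^2_\xi f)^{1/n}. \tag{6}$$

### 2.2 The boundary data

Let $h(\xi)=\sup_\Omega x\cdot\xi$. Let $\rho$ be the function, homogeneous of degree one, with $\rho(\nu(y))=\sigma(y)$ for $y\in\partial\Omega$. Put $V(y)=\nabla\rho(\nu(y))$, so that $V\cdot\nu=\sigma$. In a collar of the boundary we use the coordinates

$$x=y-tV(y),\qquad y\in\partial\Omega,\quad 0\le t\le t_1<\tfrac12 .$$

We extend $V$ as $-\partial_t$. Note that $t=d/\sigma+O(d^2)$.

Since $\mathrm{II}>0$, the functions $Ch\pm\rho$ are convex for large $C$. Comparing them with their tangent planes at $\nu(y)$ gives $|\rho(\xi)-V(y)\cdot\xi|\le C(h(\xi)-y\cdot\xi)$. It follows that $h-x\cdot\xi\ge(1-Ct)(h-y\cdot\xi)$. So for $t_1$ small,

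$$|\rho(\xi)-V(y)\cdot\xi|\le C\,(h(\xi)-x\cdot\xi)\qquad\text{for all }\xi\in\mathbf R^n. \tag{7}$$

Let $\psi$ and $\tilde\rho$ be the convolutions of $h$ and $\rho$ with a fixed radial mollifier. Then

$$\begin{gathered}h\le\psi\le h+C,\qquad|\tilde\rho-\rho|\le C,\qquad \nabla\tilde\rho-\nabla\rho=O(|\xi|^{-1}),\\ \pm D^2\tilde\rho\le CD^2\psi,\qquad D^2\psi\ge c(1+|\xi|)^{-3}I.\end{gathered} \tag{8}$$

The last inequality holds because $h-c|\xi|$ is convex and the Hessian of $|\xi|$ in a direction $e$ is $|e\wedge\xi|^2/|\xi|^3$.

### 2.3 The boundary conditions and the functional

The class $\mathcal S_{\Omega,\sigma}$ consists of the $u\in\mathcal C$, continuous on $\overline\Omega$, with the following property. Near each boundary point there are coordinates $(s,\eta)$, with $s=0$ and $|\nabla s|=\sigma^{-1}$ on $\partial\Omega$, in which $u=s\log s+f$. For $j\geq1$ and $j+k\le3$, the derivatives $\partial_s^j\nabla^k_\eta f$ are required to be $o(|\log s|)$ if $j=1$, and $o(s^{1-j})$ if $j=2,3$.

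Any $f\in\mathcal C$ is integrable, so $\int d^2\operatorname{tr}D^2f<\infty$ and $\mathcal F(f)$ is defined in $(-\infty,\infty]$. Call a function $u\in\mathcal C\cap C(\overline\Omega)$ *critical* if $L$ is integrable and

$$\int_\Omega u^{ij}\chi_{ij}=\mathcal L(\chi)\qquad\text{for }\chi=u\text{ and for all convex }\chi\in C^\infty(\overline\Omega). \tag{9}$$

The next result adapts arguments from [D1], [D2] and [CLS2].

**Proposition 1.** *(i) A solution of (1) in $\mathcal S_{\Omega,\sigma}$ is critical. (ii) A critical function minimises $\mathcal F$, and any other minimiser differs from it by an affine function. (iii) If $\mathcal F$ has a minimiser then Condition 1 holds.*

For (i), integration in $s$ shows that $\nabla_\eta f$ and $\nabla^2_\eta f$ are bounded. In the frame $(\partial_s,\partial_\eta)$ the Hessian therefore has diagonal blocks $s^{-1}(1+o(1))$ and $|\log s|(\sigma^{-1}\mathrm{II}+o(1))$, with mixed entries $O(|\log s|)$. Thus $L$ is integrable, and

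$$u^{ij}\to0,\qquad u^{ij}t_j=O(t),\qquad u^{ij}t_it_j=t(1+o(1)).$$

Test (1) against $\chi\,\kappa(t/\delta)$, where $\kappa$ vanishes near $0$ and equals $1$ on $[1,\infty)$. Since $\nabla\chi=O(|\log t|)$, the only term involving derivatives of $\kappa$ that survives as $\delta\to0$ is

$$\delta^{-2}\int\chi\,\kappa''(t/\delta)\,u^{ij}t_it_j\ \longrightarrow\ \int_0^\infty z\kappa''(z)\,dz\int_{\partial\Omega}\chi\,d\sigma=-\int_{\partial\Omega}\chi\,d\sigma .$$

This gives (9).

For (ii), let $f\in\mathcal C$, take $\chi(x)=f(\theta x)$ and let $\theta\uparrow1$. Fatou's lemma gives $\int u^{ij}f_{ij}\le\mathcal L(f)$. Hence $\mathcal F(f)-\mathcal F(u)\ge\int\sum_i(e_i-1-\log e_i)$, where the $e_i$ are the eigenvalues of $D^2f$ relative to $D^2u$. The integrand is positive unless all $e_i=1$.

For (iii), compare a minimiser $u$ with $u+\epsilon\chi$ and let $\epsilon\downarrow0$. This gives $\mathcal L(\chi)\ge\int u^{ij}\chi_{ij}$ for smooth convex $\chi$. So $\mathcal L$ vanishes on affine functions. By approximation, for any continuous convex $f$, the number $\mathcal L(f)$ controls the mass of $D^2f$ on each compact set. If Condition 1 failed, there would be normalised $f_k$ with $\int_{\partial\Omega}f_k\,d\sigma=1$ and $\mathcal L(f_k)\to0$. These would tend to zero locally uniformly. Monotonicity along rays gives $\int_{\{d<\delta\}}f_k\le C\delta$, so $\int Af_k\to0$ and $\mathcal L(f_k)\to1$, a contradiction.

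Corollary 1 follows from Theorem 1 and Proposition 1.

## 3. Sections with exponential density

### 3.1 Normalisation

Here $\phi$ is any $C^2$ function on $\mathbf R^n$ with positive Hessian, and $\mu=\det D^2\phi\,d\xi=e^{-L}d\xi$. Let $H$ be $\phi$ minus its tangent plane at a point $\xi_0$, and put $S_T=\{H<T\}$. These sections are bounded. We assume that, for some affine function $\ell$,

$$\operatorname{osc}_{S_{T_0}}(L-\ell)\le\Lambda .$$

Constants in (3.1) and (3.2) depend only on $n$ and $\Lambda$. The oscillation of $\ell$ itself may be arbitrarily large. Put $m(T)=\inf_{S_T}\ell$.

**Lemma 1.** *For $T\le T_0$ there are affine coordinates $\zeta$ in which $S_T$ lies in the positive orthant and $\tilde H=H/T$ satisfies*

$$\det D^2_\zeta\tilde H\simeq e^{-\sum\zeta_i}\quad\text{on }S_T. \tag{10}$$

*The measure $\tilde\mu=\det D^2_\zeta\tilde H\,d\zeta$ satisfies $\tilde\mu(S_{T/2})\simeq\tilde\mu(S_T)\simeq1$. Moreover $m(T)\ge m(T/2)-C$.*

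If $\operatorname{osc}_{S_T}\ell<1$ the last statement is trivial, and for the others we may replace $\ell$ by any affine function of oscillation one. So assume $\operatorname{osc}_{S_T}\ell\ge1$.

Apply John's lemma to $S'=S_T\cap\{\ell<m(T)+1\}$. It gives affine coordinates $\eta$, with origin at a minimum point of $\ell$ on $\overline{S_T}$ and with $\eta_n=\ell-m(T)$, such that $S'$ lies in $B_C$ and contains a ball $B$ of radius $c$. By convexity $|\eta|\le C(1+\eta_n)$ on all of $S_T$. For a small constant $\epsilon$, the coordinates

$$\zeta_i=\frac{1+\eta_n}n+\epsilon\eta_i\quad(i<n),\qquad\zeta_n=\frac{1+\eta_n}n-\epsilon\sum_{i<n}\eta_i$$

are positive on $S_T$. Their sum is $1+\eta_n$, so $\det D_\zeta^2\tilde H\simeq\kappa e^{-\sum\zeta_i}$ for some number $\kappa>0$.

Since $0\le\tilde H\le1$ on $B$, the gradient image of the concentric half ball is bounded, and so $\kappa\le C$. The comparison principle gives $\tilde H\ge1+C\kappa^{1/n}(\sum e^{-\zeta_i}-n)$ on $S_T$. Evaluating at $\xi_0$ gives $\kappa\ge c$. This proves (10) and $\tilde\mu(S_T)\simeq1$.

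Comparison with a quadratic on $B$ now shows that $\tilde H<1-c$ on the half ball. Hence $\mu(S_{(1-c)T})\ge c\,\mu(S_T)$ and $m((1-c)T)\le m(T)+1$. A bounded number of repetitions finishes the proof.

### 3.2 A Hölder estimate

The next lemma is the real Alexandrov estimate applied in $\mathbf C^n$, a device of Cheng and Yau (see [B]).

**Lemma 2.** *Let $U\subset S_T$ be open. If $w\le0$ on $\partial U$ and $T\Delta w\ge-1$ in $U$, then $\sup_Uw\le C\tilde\mu(U)^{1/2n}$.*

Put $\zeta_i=-\log|z_i|^2$. Then $U$ becomes an open subset of the unit polydisc, of volume comparable to $\tilde\mu(U)$. At a point where the real Hessian of $w$ in $z$ is nonpositive, so is $D^2_\zeta w$, and (10) gives

$$\det(-w_{z_i\bar z_j})=e^{\sum\zeta_i}\det(-D_\zeta^2w)\le C.$$

At such a point the real Hessian determinant is at most $4^n$ times the square of the complex one. The Alexandrov estimate in $\mathbf R^{2n}$ ([GT], Lemma 9.2) gives the result.

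**Proposition 2.** *There is $\alpha\in(0,\frac12)$ such that, for $f\in C^2(\overline{S_{T_0}})$ and $T\le T_0$,*

$$\operatorname{osc}_{S_T}f\le C(T/T_0)^\alpha\big(\operatorname{osc}_{S_{T_0}}f+T_0\sup|\Delta f|\big).$$

For bounded $\ell$ this is due to Caffarelli and Gutiérrez [CG] (see also [TW]). Our proof combines Moser's logarithmic test function with the Brascamp–Lieb inequality [BL]. The latter says that, for a probability measure $e^{-\Phi}d\zeta$ on a convex set with $D^2\Phi>0$, the variance of a function $k$ is at most $\int\Phi^{ij}k_ik_j\,e^{-\Phi}$. For its role as a Poincaré inequality for Hessian metrics, see [K].

We claim that there is $\epsilon>0$ with the following property. If $f\ge0$ and $T\Delta f\le\epsilon$ on $S_T$, and $f\ge1$ on at least half of the $\mu$-measure of $S_{T/2}$, then $f\ge\sqrt\epsilon/8$ on $S_{T/4}$.

Work with $\tilde H$, $\tilde\mu$, $\tilde\Delta=T\Delta$ and the Hessian metric of $\tilde H$. The function $k=-\log(f+\epsilon)$ satisfies $\tilde\Delta k\ge|dk|^2-1$. The function $\eta=1-\tilde H$ vanishes on $\partial S_T$, and $\int|d\eta|^2d\tilde\mu=n\int\eta\,d\tilde\mu\le C$. Testing with $\eta^2$ gives $\int_{S_{T/2}}|dk|^2d\tilde\mu\le C$.

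Apply the Brascamp–Lieb inequality on $S_{T/2}$ with $\Phi=\tilde H+\sum\zeta_i+\text{const}$. By Lemma 1, the resulting measure is comparable to $\tilde\mu$. Since $k\le0$ on half the mass, we get $\int_{S_{T/2}}k_+^2\,d\tilde\mu\le C$. Therefore

$$\tilde\mu\big(S_{T/2}\cap\{f<\sqrt\epsilon\}\big)\le C/\log^2\epsilon .$$

The function $w=\frac12-\tilde H-f/\sqrt\epsilon$ is positive only inside this set, and $\tilde\Delta w\ge-n-1$. For small $\epsilon$, Lemma 2 gives $w\le\frac18$. This proves the claim.

For general $f$, apply the claim to $2(f-\inf f)/\operatorname{osc}f$ or to $2(\sup f-f)/\operatorname{osc}f$. We obtain

$$\operatorname{osc}_{S_{T/4}}f\le(1-c)\operatorname{osc}_{S_T}f+CT\sup|\Delta f|,$$

and iteration proves the proposition.

### 3.3 Results from the literature

We use two theorems of Caffarelli [C1] about convex Alexandrov solutions whose density is locally bounded between positive constants. First, a contact set with a supporting plane is either a point or has no extreme points in the domain. Second, a strictly convex solution with Hölder continuous density satisfies interior $C^{2,\alpha}$ estimates. Together with the geometry of sections [G], Proposition 2 and linear theory, they give the following well-known statement (compare [D2], (5.1)).

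**Proposition 3.** *Suppose $\phi$ is smooth and $\operatorname{osc}L+T\sup|\Delta L|\le\Lambda$ on $S_T$. Choose affine coordinates in which $S_T$ lies between concentric balls of radii $1$ and $n$. Then $S_{T/2}$ contains $B_c(\xi_0)$. On $S_{T/2}$ the function $H/T$ has Hessian comparable to $I$ and is bounded in $C^{3,1/2}$, with constants depending only on $n,\Lambda$. If $T\Delta L$ has bounded derivatives of all orders in the dual coordinates, then so does $H/T$.*

Consider also a family of entire functions with $\phi-h$ uniformly bounded and $L$ locally uniformly bounded. No member or limit of the family is affine on a line, so all are strictly convex, by Caffarelli's first theorem. By compactness, sections of small height centred in a fixed ball have uniformly small diameter. They also contain balls of radius $cT$. So Proposition 2 gives uniform local Hölder estimates for functions $f$ with $f$ and $\Delta f$ locally bounded.

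## 4. Existence and bounds for the determinant

For $0<s\le1$, an *$s$-solution* is a smooth convex $\phi$ such that $\nabla\phi$ is a diffeomorphism of $\mathbf R^n$ onto $\Omega$, $\phi(0)=0$, the functions $\phi-h$ and $L-\rho$ are bounded, and

$$\Delta L=sA+(1-s)\Delta\tilde\rho. \tag{11}$$

The condition $\phi(0)=0$ means $\min u=0$, and it implies $\phi\le h$. This family is an analogue of the twisted path used in [CC].

**Theorem 2.** *Under Condition 1 there is a $1$-solution with $|\phi-h|+|L-\rho|\le C$. Its Legendre transform is critical.*

### 4.1 Integration by parts

Suppose for now only that $\phi$ is $C^2$, that $\nabla\phi$ is a diffeomorphism onto $\Omega$, that $\phi(0)=0$, and that $e^{-L}$ decays exponentially in $\xi$. Then $\nabla u\in L^{n+1}(\Omega)$. By Morrey's inequality $u$ is continuous on $\overline\Omega$, and $\phi-h$ is bounded.

Let $W(x)=\nabla\tilde\rho(\xi(x))$. As $x\to y\in\partial\Omega$ we have $|\xi|\to\infty$ while $h(\xi)-x\cdot\xi$ stays bounded. Hence $\xi/|\xi|\to\nu(y)$ and $W\to V(y)$. The function $\Delta\psi\ge0$ is the divergence of a bounded vector field, so it is integrable. By (8), so is $\Delta\tilde\rho=\operatorname{div}W$. For $\chi=u$ or $\chi\in C^\infty(\overline\Omega)$ we obtain

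$$\int_\Omega(\chi\,\Delta\tilde\rho+W\cdot\nabla\chi)=\int_{\partial\Omega}\chi\,d\sigma. \tag{12}$$

These functions $\chi$ have finite energy $\int|d\chi|_g^2$, because $\int_{B_R}\operatorname{tr}D^2\phi\,d\xi\le CR^{n-1}$.

Next, $\int_{\{\psi<R\}}|d\psi|_g^2=\int(R-\psi)_+\Delta\psi\le CR$. So the usual cut-offs $\eta_R=\eta(\psi/R)$ satisfy $\int(|\Delta\eta_R|+|d\eta_R|_g^2)\to0$. Let $F$ be bounded with $\Delta F$ integrable. The identity $\int\eta_R|dF|_g^2=\frac12\int F^2\Delta\eta_R-\int\eta_RF\Delta F$ shows that $F$ has finite energy, and then

$$\int\langle dF,d\chi\rangle_g=-\int\chi\,\Delta F. \tag{13}$$

For an $s$-solution take $F=\tilde\rho-L$, so that $\Delta F=s(\Delta\tilde\rho-A)$. Integration by parts in $\xi$, against the decaying density $e^{-L}$, gives $\int u^{ij}\chi_{ij}=\int v\cdot\nabla\chi$. Also $v\cdot\nabla\chi=W\cdot\nabla\chi-\langle dF,d\chi\rangle_g$. With (12) and (13), this yields, for $\chi$ as in (9),

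$$\int_\Omega u^{ij}\chi_{ij}=s\mathcal L(\chi)+(1-s)\int_\Omega W\cdot\nabla\chi. \tag{14}$$

In particular a $1$-solution is critical.

### 4.2 Applications of the maximum principle

**Proposition 4.** *For $0<s<1$, every $s$-solution satisfies $|\phi-h|+|L-\rho|\le C$, with $C$ independent of $s$.*

We first show that $\int_\Omega|\xi|\,dx\le C$. Put $q=\nabla u(0)$. On a chord, the total variation of a nonnegative convex function is at most the sum of its end values. So Condition 1 gives $\mathcal L(u)\ge c\int|\xi-q|$. Also $W\cdot\xi\ge c|\xi|-C$.

Take $\chi=u$ in (14). If $s\le\frac12$ the desired bound follows at once. If $s\ge\frac12$ we get $\int|\xi-q|\le C$, and it remains to bound $q$. Linear functions $\chi$ in (14) give $\int W=0$. But if $|q|$ is large, then $q\cdot W\ge c|q|$ wherever $|\xi-q|\le c|q|$, which is everywhere except on a set of measure $C/|q|$. Since $W$ is bounded, $|q|\le C$.

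Taking $\chi=|x|^2$ in (14) gives in addition $\int e^{-L/n}dx\le C$.

Choose $K$ with $|\Delta\tilde\rho|\le(K-2)\Delta\psi$. For $0<\epsilon\le1$ put

$$F_\epsilon=F+K(\psi-\phi)-\epsilon\psi,\qquad\text{so that}\qquad\Delta F_\epsilon\ge\Delta\psi-C.$$

For every $b\in\mathbf R^n$ with $|b|\le c\epsilon$, the function $F_\epsilon-b\cdot\xi$ attains its maximum. At the maximum points $\det(-D^2F_\epsilon)\le C\det D^2\phi$, and $\nabla F_\epsilon$ maps them onto a ball of radius $c\epsilon$. So these points fill $dx$-measure at least $c\epsilon^n$. By the two integral bounds, one of them has $|\xi|\le C_\epsilon$ and $L\ge-C_\epsilon$. Comparing with that point, and using $\phi\le\psi$, we get

$$F\le C_\epsilon+C\epsilon|\xi|\qquad\text{on }\mathbf R^n.$$

For a fixed small $\epsilon$ this gives $e^{-L}\le Ce^{-c|\xi|}$. Morrey's inequality then gives $|\phi-h|\le C$. By (6) and (8), $\Delta\psi\to\infty$ uniformly as $|\xi|\to\infty$.

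At a maximum of $F_\epsilon$ we have $\Delta\psi\le C$. So $|\xi|\le C$ there, and hence $F\le C$ there. Letting $\epsilon\to0$ gives $F\le C$ everywhere. Likewise $\Delta\psi\le C$ at a minimum of $F-K(\psi-\phi)+\epsilon\psi$. There $|\xi|\le C$, and $L\le C$ by (6). Letting $\epsilon\to0$ gives $F\ge-C$.

### 4.3 Proof of Theorem 2

Write $\|F\|_*=\sup|F|/(1+|\xi|)^{1/2}$, and fix $M$ large. Let $F$ be locally Hölder continuous with $\|F\|_*\le M$. By [Br] and [C2] there is a unique convex $\phi$, with $\phi(0)=0$, whose gradient carries $c_Fe^{F-\tilde\rho}d\xi$ to Lebesgue measure on $\Omega$. Here $c_F$ normalises the mass. This $\phi$ is an Alexandrov solution of $\det D^2\phi=c_Fe^{F-\tilde\rho}$. As in (4.1), $\phi-h$ is bounded in terms of $M$. By (3.3), $\phi$ is strictly convex and locally $C^{2,\alpha}$, and $\nabla\phi$ is a diffeomorphism onto $\Omega$.

Suppose $\|w\|_*\le M$ and $\Delta w=s(\Delta\tilde\rho-A)$ for some $s\in[0,1]$. Applying (3.3) to $w-s\tilde\rho$ bounds $w$ in $C^{\alpha_j}(B_j)$ by a number $M_j$, where $\alpha_j$ and $M_j$ depend only on $j$, $M$ and the data. Let $\mathcal K$ be the set of $F$ with $F(0)=0$ and $\|F\|_*\le M$ that satisfy all these Hölder bounds. It is convex, and compact for locally uniform convergence. By uniqueness, $\phi$ depends continuously on $F\in\mathcal K$ in $C^2_{\rm loc}$.

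Uniformly over $\mathcal K$, every bounded $w$ with $w(0)=0$ satisfies

$$\sup|w|\le C_{\mathcal K}N,\qquad N=\sup\frac{|\Delta w|}{1+\Delta\psi}. \tag{15}$$

Indeed, outside a fixed ball $B_R$ the bounded function $\phi-\psi$ satisfies $\Delta(\phi-\psi)\le-\frac14(1+\Delta\psi)$. Apply the maximum principle there to $\pm w-8N(\phi-\psi)-\epsilon\psi$, and let $\epsilon\to0$. This gives $\sup|w|\le\sup_{B_R}|w|+CN$. If (15) failed, compactness would produce a solution of $\Delta w=0$ with $w(0)=0$ and $\max|w|=1$, contrary to the strong maximum principle.

We now solve $\Delta w=\Delta\tilde\rho-A$. The function $C(\phi-\psi+C/\epsilon)$ is a barrier for $\Delta w_\epsilon-\epsilon w_\epsilon=\Delta\tilde\rho-A$. So exhaustion by balls gives a solution with $|\epsilon w_\epsilon|\le C$. By (15), a subsequence of $w_\epsilon-w_\epsilon(0)$ converges to a bounded $w$ with $\Delta w=\Delta\tilde\rho-A+c$ for some constant $c$. Taking $\chi=1$ in (12) and (13), and using $\mathcal L(1)=0$, shows that $c=0$. By (15), this $w$ is unique and uniformly bounded. Hence $w$ and $\|w\|_*$ depend continuously on $F$.

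Given $s_0\in(0,1)$, the map $F\mapsto sw$ with $s=\min(s_0,M/\|w\|_*)$ is a continuous self-map of $\mathcal K$. The Schauder–Tychonoff theorem gives a fixed point. It is smooth by elliptic regularity, and its $\phi$ is an $s$-solution. Proposition 4 gives $\sup|F|\le C$ with $C$ independent of $M$. If $M>C$, this forces $s=s_0$.

Finally let $s_0\uparrow1$. Applying (3.3) to $L-(1-s_0)\tilde\rho$, and then Schauder theory, gives local bounds on all derivatives. A subsequence converges to the required $1$-solution.

With Proposition 1, this proves all of Theorem 1 except the statements near the boundary. From now on $u$ is the solution given by Theorem 2. Normalising it changes it by a bounded affine function, which does not affect those statements.

## 5. Rescaling at the boundary

### 5.1 The size of the sections

In the collar put $p=V\cdot\nabla u=-u_t$. For $x=y-tV(y)$, choose a linear map $E_x$ with $E_x^{\mathsf T}D^2u(x)E_x=tI$, and set

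$$\tilde u(z)=t^{-1}\big(u(x+E_xz)-u(x)-\nabla u(x)\cdot E_xz\big).$$

**Proposition 5.** *We have $u_{tt}\simeq1/t$ and $|\nabla u|\le C|\log t|$. On a ball $B_c$ the function $\tilde u$ is defined, has Hessian comparable to $I$, and is bounded in $C^{3,1/2}$. With $a=V(y)$ held fixed, $L-a\cdot\xi$ has oscillation at most $Ct^\alpha$ on $x+E_xB_c$, and $|d(L-a\cdot\xi)|_g\le Ct^{\alpha-1/2}$ at $x$.*

Fix $y$, let $t$ vary, and centre the sections at $\xi(t)=\nabla u(y-ta)$. On $S_T$ we have $h(\xi)-x\cdot\xi\le T+C$. So Theorem 2 and (7) give

$$|L-a\cdot\xi|\le C(1+T)\quad\text{on }S_T .$$

Thus Section 3 applies, for any bounded $T_0$, with $\ell=a\cdot(\xi-\xi(t))$. Also $p\ge c|\xi|-C$, so $p$ increases to $\infty$ as $t\downarrow0$.

Let $\theta=\theta(t)$ be the greatest height such that $|\ell|\le1$ on $S_\theta$. Along the ray $\xi(t)+r\nu(y)$ we have $\ell=r\sigma$ and $H<rt\sigma$. Hence $\theta\le t$. Proposition 3 applies on $S_\theta$, and $|\nabla\ell|\simeq1$ in its coordinates. It follows that $-p'=u_{tt}\simeq1/\theta$ and $|p''|\le C/\theta^2$. Regarding $t$ as a function of $p$, we have

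$$-\frac{dt}{dp}\simeq\theta,\qquad\Big|\frac{d^2t}{dp^2}\Big|\le C\Big|\frac{dt}{dp}\Big| .$$

We claim that $\theta\ge ct$. Fix $t^0\le t_1$, with corresponding values $x^0,\xi^0,p^0$. For $t<t^0$ put $r=t^0-t$ and $D=p-p^0$. For the sections centred at $\xi(t)$,

$$\ell(\xi^0)=-D,\qquad H(\xi^0)=u(x)-u(x^0)-rp^0\le\min(C,rD).$$

Iterating Lemma 1 upwards from the height $\theta$ gives $D\le C(1+\log_+(rD/\theta))$. So there is a constant $D_0$ such that

$$\frac{dr}{dp}\le C\theta\le Cr\,e^{-c(p-p^0)}\qquad\text{for }p\ge p^0+D_0. \tag{16}$$

Since $r\to t^0$ as $p\to\infty$, integrating (16) gives $t^0\le Cr(p^0+D_0)$. The bound on $d^2t/dp^2$ gives $r(p^0+D_0)\le C\theta(t^0)$. This proves the claim.

Thus $u_{tt}\simeq1/t$, and integration gives $|\nabla u|\le C|\log t|$. The bounds on $\tilde u$ are the Legendre transform of Proposition 3. Since $\Delta(L-a\cdot\xi)=A$, Proposition 2 with $T_0=1$ gives the oscillation bound. The interior gradient estimate in the variable $z$ gives the last assertion.

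### 5.2 The limits are flat

The ellipsoid $x+E_xB_c$ lies in $\Omega$, and $\Omega$ lies in a ball of bounded radius tangent to it at $y$. Hence $\|E_x\|\le C\sqrt t$, which says that $(u^{ij})\le CI$.

The function $\tau(z)=t(x+E_xz)/t(x)$ is positive and equals $1$ at the origin. Its second derivatives are bounded and its third derivatives are $O(\sqrt t)$. So its gradient is bounded too, and after shrinking $c$ we may assume $\tau\ge\frac12$.

Take any sequence of points with $t\to0$, allowing the data to vary subject to the fixed bounds. Along a subsequence we have

$$\tilde u\to U\text{ in }C^3,\qquad E_x/\sqrt t\to E,\qquad tE_x^{-1}V(y)\to a\neq0,$$

and $\tau$ converges to a quadratic polynomial, which we still call $\tau$. By Proposition 5,

$$\log\det D^2U=a\cdot\nabla U,\qquad D^2U(0)=I,\qquad a\cdot\nabla\tau=-1 .$$

In particular $U$ is smooth. The range of $E$ is tangent to the boundary. Since $\mathrm{II}>0$, we have $D^2\tau(e,e)<0$ whenever $Ee\ne0$, and $\tau$ is affine if $E=0$.

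**Proposition 6.** *In every such limit $E=0$, and*

$$D^3U=-\tau^{-2}\,d\tau\otimes d\tau\otimes d\tau,\qquad D^2U(a,\cdot)=-d\tau/\tau. \tag{17}$$

Let $\Phi$ be the Legendre transform of $U$. In this proof, $\Delta=U^{ij}\partial_i\partial_j-a\cdot\nabla$ and the norms are those of $U$. As in Pogorelov's estimate, we differentiate twice the equation for $U$ and the equation $\log\det D^2\Phi=-a\cdot\xi$. For constant vectors $b,e$ this gives

$$\Delta U_{bb}=|D^2U_b|^2,\qquad\Delta\Phi_{ee}=|D^2\Phi_e|^2. \tag{18}$$

By Cauchy–Schwarz, $\log U_{bb}$ and $\log\Phi_{ee}$ are subharmonic. If $\Delta\log U_{bb}=0$ at a point, then $D^2U_b$ is a multiple of $(D^2Ub)\otimes(D^2Ub)$ there.

Consider the four bounded functions

$$I_1=\|(u^{ij})\|,\qquad I_2=|dt|_g^2/t,\qquad I_3=t\,|dL|_g^2,\qquad I_4=t\,|D^3u|_g^2 .$$

In a limit they become

$$\|E(D^2U)^{-1}E^{\mathsf T}\|,\qquad|d\tau|^2/\tau,\qquad\tau U_{aa},\qquad\tau|D^3U|^2 .$$

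Let $Z\subset\mathbf R^4$ be the compact set of all their limiting values along sequences as above. Each point of $Z$ is attained at the origin of some limit, and every value taken in any limit lies in $Z$. So a limit that maximises some $I_j$ over $Z$ has an interior maximum of $I_j$ at the origin.

*Step 1.* Suppose $\max_ZI_1>0$. Among the points of $Z$ maximising $I_1$, choose one minimising $I_3$, and take a corresponding limit. Let $e_0$ be a top unit eigenvector of $EE^{\mathsf T}$, and put $e=E^{\mathsf T}e_0$. Then $\Phi_{ee}\le I_1$, with equality at $0$. By (18) and the strong maximum principle, $\Phi_{ee}$ is constant and $D^2\Phi_e=0$. Hence $D^2U=I$ along the line $z=se$. On this line $I_1$ is maximal and $I_3=|a|^2\tau$. But $Ee\neq0$, so $\tau$ is strictly concave along the line. This contradicts the minimality of $I_3$.

Thus in every limit $E=0$, the function $\tau$ is affine, and $\Delta\tau=1$.

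*Step 2.* We now have $\Delta\log\tau=(1-I_2)/\tau$, and $|d\tau|^2=\Phi_{ee}$ for $e=\nabla\tau$. So $\Delta\log I_2\ge(I_2-1)/\tau$. At a maximum this gives $I_2\le1$. Hence $I_2\le1$, and $\log\tau$ is subharmonic, in every limit.

*Step 3.* Take a limit maximising $I_3=\tau U_{aa}$. Both $\log\tau$ and $\log U_{aa}$ are subharmonic, so $\Delta\log U_{aa}=0$ at the origin. There $D^2U_a=\kappa\,(D^2Ua)\otimes(D^2Ua)$ for some $\kappa$. The equation gives $U^{ij}U_{aij}=U_{aa}$, so $\kappa=1$ and $\partial_a\log U_{aa}=U_{aa}$. At the maximum we also have $\partial_a\log U_{aa}=-\partial_a\log\tau=1/\tau$. Hence $\max_ZI_3=1$.

In any limit, therefore, $1=(a\cdot\nabla\tau)^2\le I_2I_3\le1$. The equality case of Cauchy–Schwarz gives the second formula in (17). So in affine coordinates $(z',\tau)$ with $a=-\partial_\tau$, we have $U=\tau\log\tau+U'(z')$ modulo affine functions.

*Step 4.* Now $I_4=1+\tau|D^3U'|^2$. This can have an interior maximum only where $D^3U'=0$. So $\max_ZI_4=1$, and $D^3U'=0$ in every limit. This proves Proposition 6.

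### 5.3 Charts modelled on a half-space

For $x=y-tV(y)$, let $Q$ be the restriction of $D^2u(x)$ to $T_y\partial\Omega$. Choose a basis $w_1,\dots,w_{n-1}$ of this space with $Q(w_a,w_b)=t\delta_{ab}$, and put

$$\Psi_x(z)=y+\sum_{a<n}z_aw_a-z_ntV(y),\qquad u_x=t^{-1}u\circ\Psi_x .$$

Thus $\Psi_x(e_n)=x$.

**Corollary 2.** *As $t\to0$, the function $u_x$ converges modulo affine functions to*

$$u_*=\tfrac12|z'|^2+z_n\log z_n,$$

*in $C^3$ on compact subsets of $\{z_n>0\}$, uniformly in the data. For small $t$, for $w'\in T_y\partial\Omega$ and for any $\epsilon>0$,*

$$|w'+rV|_g^2\simeq Q(w')+r^2/t,\qquad cI\le Q\le C_\epsilon t^{-\epsilon}I. \tag{19}$$

Since $E=0$ in every limit, $|w_a|=o(\sqrt t)$. Hence $t\circ\Psi_x/t(x)\to z_n$ locally uniformly, with derivatives. The second formula in (17) gives $D^2u_x(e_n)\to I$, and the first gives convergence near $e_n$.

If the Hessians converge at a point $z$, apply Propositions 5 and 6 at $\Psi_x(z)$. They extend the convergence to a ball about $z$ whose radius is locally bounded below. Finitely many such steps reach any compact set.

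Finally $\partial_n\partial_a\partial_bu_x(e_n)\to0$, which means that $\pm t\,\partial_tQ\le o(1)Q$. Integrating in $t$ gives the upper bound on $Q$. The lower bound follows from $(u^{ij})\le CI$.

## 6. Estimates for higher derivatives

### 6.1 A linear estimate

Put $G=L-p$, a bounded function on the collar, and

$$\mathcal Pf=u^{ij}f_{ij}-V\cdot\nabla f .$$

This is the linearisation of $u\mapsto\log\det D^2u-V\cdot\nabla u$. For a small constant $t_2$ and $t\le t_2$, define

$$[f](x)=t^{-1/2}\sup\big\{|df(x')-df(x)|_{g(x)}:\ |x'-x|_{g(x)}\le\tfrac12\sqrt t\big\},$$

$$\|f\|_\beta=\sup_{t\le t_2}t^\beta\big(|\nabla f|+[f]\big).$$

In the chart $\Psi_x$, the quantity $[f](x)$ measures the oscillation of $\nabla(t^{-1}f\circ\Psi_x)$ on a fixed ball.

Join $x$ to the region $t\simeq t_2$ through the points $x_j$, $0\le j\le J$, with the same $y$ and with $t$-coordinates $s_j=(4/3)^jt$. By (19), for a unit vector $w'\in T_y\partial\Omega$,

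$$\begin{aligned}|\nabla f(x)|&\le C\sum_j[f](x_j)+|\nabla f(x_J)|,\\ |w'\cdot\nabla f(x)|&\le C_\epsilon\sum_js_j^{1/2-\epsilon}[f](x_j)+|\nabla f(x_J)| .\end{aligned} \tag{20}$$

Consequently

$$|w'\cdot\nabla f|+|df|_g\le C_{\beta,\epsilon}\|f\|_\beta\,(1+t^{1/2-\beta-\epsilon}). \tag{21}$$

**Lemma 3.** *Let $0<\gamma\le\beta<1$. If $\|f\|_\beta\le M$ and $|\mathcal Pf|\le Mt^{-\gamma}$, then $\|f\|_\gamma\le C_{\beta,\gamma}M$.*

We use a scaling argument in the manner of Simon [S]. For $0<\delta\le1$ let $m(t)=t^{-\gamma}+\delta t^{-\beta}$, and let $N=\sup[f]/m$, which is finite. By (20), $|\nabla f|\le C(N+M)m$. So it suffices to prove $N\le CM$ independently of $\delta$.

If this fails, there is a sequence of examples with $N=1$ and $M\to0$, and of points $x$ with $[f](x)\ge m(t)/2$. Since $[f]\le Mt^{-\beta}$, these points have $t\to0$. Put

$$\tilde f=\frac{f\circ\Psi_x-l}{t\,m(t)},$$

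where $l$ is the affine function of $z'$ that makes $\tilde f$ and its $z'$-derivatives vanish at $e_n$. Let $k(z_n)=z_n^{-\gamma}+z_n^{-\beta}$. On any compact subset of the half-space, far enough along the sequence, $|\tilde f_n|$ and $[\tilde f]$ are at most $Ck(z_n)$. So the functions $\tilde f$ are locally bounded in $C^1$.

By Corollary 2 and (19), the rescaled operators converge to

$$\mathcal P_*=z_n\partial_n^2+\partial_n+\sum_{a<n}\partial_a^2 .$$

The rescaled right-hand sides tend to zero. Indeed $M\to0$, and $l$, viewed as a function on $\Omega$, satisfies $\mathcal Pl=-(V-V(x))\cdot\nabla l=o(m(t))$. Interior $W^{2,q}$ estimates give a $C^1_{\rm loc}$ limit, still called $\tilde f$. It is not affine and satisfies $\mathcal P_*\tilde f=0$. We have $|\tilde f_n|\le Ck$, and interior estimates for $\tilde f_a$ give $|\tilde f_{ab}|\le Ck$ for $a,b<n$.

With $z_n=|w|^2/4$ and $w\in\mathbf R^2$, the operator $\mathcal P_*$ is the Laplacian of $\mathbf R^{n-1}\times\mathbf R^2$. Since $k$ is integrable at $0$, the function $\tilde f$ is locally bounded. So it extends harmonically across $\{w=0\}$. The average of $k$ over large balls tends to zero, and the mean value property gives $\tilde f_{ab}=0$. Then $z_n\tilde f_n$ is independent of $z_n$. It tends to zero as $z_n\to0$, so it vanishes. Thus $\tilde f$ is affine, a contradiction.

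### 6.2 Proof of Theorem 1(a)

Let $X$ range over a finite set of vector fields spanning the tangent spaces of $\partial\Omega$, extended to the collar so as to commute with $\partial_t$. Write $\omega_j=V^k_ju_k$. Equation (1) is equivalent to $u^{ij}L_{ij}=A+|dL|_g^2$. Substitute $L=G+V^ku_k$, and use $u^{ij}u_{ijk}=L_k$ and $V\cdot\omega=0$. We find

$$\mathcal PG=A-2\operatorname{div}V-u^{ij}V^k_{ij}u_k+|\omega+dG|_g^2 . \tag{22}$$

Differentiating $L=G+p$ along $X$ gives

$$\mathcal P(Xu)=XG+2\operatorname{div}X+u^{ij}X^k_{ij}u_k . \tag{23}$$

By Proposition 5, $|\omega|_g\le C|\log t|$ and $|dG|_g\le Ct^{\alpha-1/2}$. So $\|G\|_{1-\alpha}\le C$ and $|\mathcal PG|\le Ct^{2\alpha-1}$. Lemma 3 and (21) then give $|dG|_g\le C(1+t^{3\alpha/2-1/2})$. Repeating this with $3\alpha/2$ in place of $\alpha$, we reach $|dG|_g\le C$ after finitely many steps. Then $|\mathcal PG|\le C\log^2t$, and one more application of Lemma 3 gives $\|G\|_\epsilon\le C_\epsilon$ for all $\epsilon>0$.

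By (19) we have $|X|_g\le C_\epsilon t^{-\epsilon}$, and $c|w|\le|w|_g\le Ct^{-1/2}|w|$ for every vector $w$. So the product rule gives, for any $f$,

$$|D^2(Xf)|_g+|\nabla(Xf)|\le C_\epsilon t^{-1/2-\epsilon}\big(\sqrt t\,|D^3f|_g+|D^2f|_g+|\nabla f|\big). \tag{24}$$

In particular $\|Xu\|_{3/4}\le C$. Equation (23) and Lemma 3 improve this to $\|Xu\|_\epsilon\le C_\epsilon$. Applying (21) to $u$ and to $Xu$, we conclude that the first and second $y$-derivatives of $u$ are bounded.

In local coordinates $(y,t)$, with $\Gamma$ the Christoffel symbols of the flat connection,

$$D^2u(\partial_a,\partial_b)=u_{ab}-\Gamma^c_{ab}u_c+\Gamma^t_{ab}\,p,\qquad\Gamma^t_{ab}\big|_{t=0}=\mathrm{II}_{ab}/\sigma . \tag{25}$$

Since $u_{tt}\simeq1/t$, we have $p\simeq|\log t|$ for small $t$. So $Q\simeq|\log t|\,I$, and (3) follows from (19).

### 6.3 Proof of Theorem 1(b)

Now let $A\in C^\infty(\overline\Omega)$. Call $f$ *tempered* if $t^{k/2}|D^kf|_g\le C_kt^{-N}$ for all $k$, with $N$ independent of $k$. By the last part of Proposition 3, $u$ and $G$ are tempered. Each $X$ preserves this property.

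Let $\mathcal E$ be the set of tempered $f$ with $\|f\|_\epsilon\le C_\epsilon$ for all $\epsilon>0$. For $f\in\mathcal E$, interpolation in the charts $\Psi_x$ gives

$$t^{k/2}|D^{k+2}f|_g=O(t^{-\epsilon})\qquad\text{for all }k\ge0,\ \epsilon>0 .$$

Hence $f_t$, $f_a$, $tf_{tt}$, $\sqrt tf_{ta}$ and $f_{ab}$ are $O(t^{-\epsilon})$. Also $\|Xf\|_{3/4}\le C$, by (24).

We show by induction that $X^\kappa u$ and $X^\kappa G$ lie in $\mathcal E$ for every product $X^\kappa$ of our vector fields. We already know that $u,G\in\mathcal E$. Let $\mathcal Hf$ be the matrix of $D^2f$ in the frame $(\sqrt t\,\partial_t,\partial_a)$, and let $J$ be the Jacobian of the coordinates $(y,t)$. Then $(\mathcal Hu)^{-1}$ is bounded, and

$$\log\det\mathcal Hu+u_t=G+\log(tJ^2),\qquad\mathcal Pf=\operatorname{tr}\big((\mathcal Hu)^{-1}\mathcal Hf\big)+f_t . \tag{26}$$

Assume the assertion for products of length at most $j$, and let $|\kappa|=j+1$. The commutator of $X$ with $\mathcal H$ involves only $f_t$, $f_a$, $\sqrt tf_{ta}$ and $f_{ab}$, with coefficients smooth in $(y,\sqrt t)$. So for $f=u$ and $f=G$ we have

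$$X^\kappa\mathcal Hf=\mathcal HX^\kappa f+O(t^{-\epsilon}),$$

while all $y$-derivatives of $\mathcal Hf$ of order at most $j$ are $O(t^{-\epsilon})$. The induction hypothesis also shows that $X^\kappa G$, $X^\kappa(\sqrt t\,G_t)$ and $X^\kappa G_a$ are $O(t^{-\epsilon})$.

Applying $X^\kappa$ to the first equation in (26) gives $\mathcal PX^\kappa u=O(t^{-\epsilon})$. So $X^\kappa u\in\mathcal E$ by Lemma 3. The right side of (22) is a polynomial in $(\mathcal Hu)^{-1}$, $\nabla u$, $\sqrt t\,G_t$ and $G_a$, with coefficients smooth in $(y,\sqrt t)$. Applying $X^\kappa$ to (22) now gives $\mathcal PX^\kappa G=O(t^{-\epsilon})$, so $X^\kappa G\in\mathcal E$. This completes the induction.

Let $\mathcal O$ be the algebra of functions all of whose derivatives $(t\partial_t)^j\partial_y^k$ are $O(t^{-\epsilon})$ for every $\epsilon>0$. The $t$-curves are straight lines, so the estimates above give $u_t,G_t\in\mathcal O$. Integrating in $t$,

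$$u\in u_0(y)+t\mathcal O,\qquad G\in G_0(y)+t\mathcal O,$$

with $u_0$ and $G_0$ smooth.

By (25), the tangential block of the Hessian is $B(y)+p\,\mathrm{II}/\sigma$ modulo $t\mathcal O$, with $B$ smooth. The mixed entries lie in $\mathcal O$, and $1/u_{tt}\in t\mathcal O$. The equation $\det D^2u=e^{p+G}$ therefore reduces to

$$-p_t\,e^{-p}\,\Pi_0(y,p)\in1+t\mathcal O,\qquad\Pi_0=J(y,0)^{-2}e^{-G_0}\det(B+p\,\mathrm{II}/\sigma).$$

Put $\Pi=\sum_{j\ge0}\partial_p^j\Pi_0$. This is a polynomial in $p$ of degree $n-1$, with smooth coefficients and positive leading coefficient $e^{b(y)}$. Integrating from $t=0$ gives $\Pi e^{-p}\in t(1+t\mathcal O)$. With $\ell=|\log t|$, this reads

$$p-\log\Pi(y,p)\in\ell+t\mathcal O. \tag{27}$$

Write $p=\ell+(n-1)\log\ell+b(y)+R_1$. Then (27) becomes

$$R_1\in(n-1)\log(p/\ell)+\Theta(y,1/p)+t\mathcal O,$$

where $\Theta$ is smooth and $\Theta(y,0)=0$. Since $p\simeq\ell$, we see first that $R_1$ is bounded, and then that $R_1=O(\log\ell/\ell)$. When we differentiate in $\ell$ and $y$, the highest derivative of $R_1$ appears on the right with coefficient $O(1/\ell)$. By induction, all these derivatives are $O(\log\ell/\ell)$.

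Integrating $u_t=-p$, we obtain

$$u=u_0(y)+t\big(\log t-(n-1)\log|\log t|-1-b(y)+R\big),$$

where $R$ satisfies the same estimates as $R_1$. Passing to the distance and the nearest point is a smooth change of coordinates, which moves $y$ by $O(d)$ and has $t=d/\sigma+O(d^2)$. It preserves the form of the expansion and gives (4).

Differentiating (4) verifies the conditions defining $\mathcal S_{\Omega,\sigma}$. For $k\ge2$ it also gives $|\nabla^ku|\le C_kd^{1-k}$ and $\partial_d^ku\sim(-1)^k(k-2)!\,\sigma^{-1}d^{1-k}$. This completes the proof of Theorem 1.
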